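\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{prob}[thm]{Problem}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{(\roman{enumi})}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ob}{Ob}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\ord}{ord}

\begin{document}

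\title{Flatness and the local lifting problem in towers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
By the theorem of Obus--Wewers and Pop, cyclic extensions of $k[[t]]$ lift to characteristic zero. We prove that the universal deformation ring of a cyclic extension is a flat complete intersection over the deformation ring of each of its subextensions. So any deformation, over any complete local ring, can be lifted along any prescribed lift of a subextension, after a finite free base change. The same holds for dihedral groups of order $2p^n$ (including $p=2$), for $A_4$ in characteristic $2$, and for $\ZZ/p^n\rtimes\ZZ/e$-extensions with vanishing Katz--Gabber--Bertin obstruction. Conversely, no other Galois extension has this property in all of its subtowers.
\end{abstract}

\section{Introduction}

\subsection{The local lifting problem in towers}
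Fix an algebraically closed field $k$ of characteristic $p>0$, with ring of Witt vectors $W$. A \emph{$G$-extension} is a ring $L=k[[z]]$ with a faithful $k$-linear action of a finite group $G$, together with a uniformizer $t$ of $L^G$. Let $\CC$ be the category of complete noetherian local $W$-algebras with residue field $k$.

A \emph{deformation} of $L$ over $A\in\CC$ is an $A$-linear action of $G$ on the ring $A[[Z]]$ and an invariant element $T$, which reduce to the given action and to $t$. The ring of invariants is then $A[[T]]$. Isomorphisms of deformations are required to respect $T$ and to reduce to the identity. Deformations are classified by a ring $R(L)\in\CC$, which we also write as $R(L/k[[t]])$. If $N\subseteq G$ is normal, then taking $N$-invariants gives a homomorphism
\[
R(L^N)\longrightarrow R(L).
\]
For $N=G$ this is the structure map $W\to R(L)$. See \S\ref{Sdef} for these facts.

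\begin{prob}\label{prob}
Suppose we are given a surjection $A\to A_0$ in $\CC$, a deformation of $L$ over $A_0$, and a lift to $A$ of the induced deformation of $L^N$. Is there a finite free $A$-algebra $A'\in\CC$, with an $A$-algebra map $A'\to A_0$, and a deformation of $L$ over $A'$ that induces both of the given deformations?
\end{prob}

If $A$ is a discrete valuation ring (DVR) and $A_0=k$, then normalizing a component of $A'$ turns a solution into a lift over a DVR. So the case $N=G$, $A=W$, $A_0=k$ is the classical local lifting problem. Allowing any $N$ and any DVR of characteristic zero gives the refined lifting problem of Sa\"idi \cite{Sa}.

\subsection{Previously known results}
Cyclic extensions were lifted by Oort, Sekiguchi and Suwa in degree $p$ \cite{OSS}, and by Green and Matignon in degree $p^2$ \cite{GM}. The main theorem of Obus and Wewers \cite{OW} treats degree $p^n$ under a condition on the ramification breaks, and Pop \cite{Pop} removed that condition.

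For noncyclic groups, lifting is known for $(\ZZ/2)^2$ \cite{Pa}, for the dihedral groups of order $2p$ and $8$ \cite{BW,We}, and for $A_4$ \cite{ObA4}. Obus \cite{Ob} conjectured that the Katz--Gabber--Bertin (KGB) obstruction is the only one when the $p$-Sylow subgroup is cyclic. Two recent preprints address this. Hayashi \cite{Ha} lifts all dihedral extensions of degree $2p^n$ for odd $p$. Kalita and Ray \cite{KR} lift the metacyclic extensions with vanishing KGB obstruction, and they allow a lift over a DVR of the quotient by a $p$-subgroup to be prescribed. Earlier, Dang \cite{Da} studied the corresponding question for cyclic towers over DVRs of characteristic $p$.

In all of these results $A_0=k$ and $A$ is a DVR. They produce points of $R(L)$, and do not describe it as an algebra over $R(L^N)$. The study of the deformation rings was begun by Bertin and M\'ezard \cite{BM}, who set up the obstruction theory and found the dimension for $G=\ZZ/p$. The weakly ramified case is worked out in \cite{CM}.

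\subsection{Main result}
We always write $G=P\rtimes C$, with $P$ a $p$-group and $C$ cyclic of order $e$ prime to $p$.

\begin{defn}
The extension $L$ is of \emph{Oort type} if one of the following holds.
\begin{itemize}
\item[(a)] $G$ is cyclic.
\item[(b)] $P$ is cyclic and nontrivial, $e>1$, and the first ramification break of $L/L^P$ is congruent to $-1$ modulo $e$.
\item[(c)] $p=2$, and $G$ is $A_4$ or a dihedral $2$-group of order at least $4$.
\end{itemize}
\end{defn}

The congruence in (b) is the vanishing of the KGB obstruction (\cite{Ob}, Proposition 1.6). It holds for every dihedral extension of degree $2p^n$ with $p$ odd.

For $1\ne g\in G$ put $i(g)=\ord_z(gz-z)$. This depends only on $D=\langle g\rangle$, so we also write $i(D)$. With $\varphi$ and $\mu$ the functions of Euler and M\"obius, define the \emph{branch number}
\begin{equation}\label{Eb}
b(L)=\frac1{|G|}\sum_{1\ne D\subseteq G\text{ cyclic}}\bigl(\varphi(|D|)-\mu(|D|)\bigr)\,i(D).
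\end{equation}
If $L$ lifts to characteristic zero, then the lift has $b(L)$ branch points (Lemma \ref{Ladd}).

\begin{thm}\label{Tmain}
Let $L$ be a $G$-extension of Oort type, let $N\subseteq G$ be normal, and put $\delta=b(L)-b(L^N)$.
\begin{enumerate}
\item There is an isomorphism of $R(L^N)$-algebras
\[
R(L)\cong R(L^N)[[X_1,\dots,X_{r+\delta}]]/(f_1,\dots,f_r),
\]
where $f_1,\dots,f_r$ reduce to a regular sequence in $k[[X_1,\dots,X_{r+\delta}]]$. In particular, $R(L)$ is faithfully flat over $R(L^N)$, of relative dimension $\delta$.
\item Problem \ref{prob} always has a solution, in which the rank of $A'$ over $A$ depends only on $L$ and $N$.
\end{enumerate}
\end{thm}

For a $\ZZ/p^n$-extension $L_n$ with upper breaks $(m_1,\dots,m_n)$ and subextensions $L_j$, every arrow in
\[
W\to R(L_1)\to R(L_2)\to\cdots\to R(L_n)
\]
is thus a flat complete intersection. The relative dimensions are $m_1+1$, $m_2-m_1$, \dots, $m_n-m_{n-1}$.

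The hypothesis of Theorem \ref{Tmain} is optimal in the following sense.

\begin{thm}\label{Tconv}
For any prime $p$, any finite group $G$ and any $G$-extension $L$, the following are equivalent.
\begin{enumerate}
\item $L$ is of Oort type.
\item For all $N\trianglelefteq H\subseteq G$, Problem \ref{prob} for $L/L^H$ and $N$ always has a solution.
\item For all $N\trianglelefteq H\subseteq G$, the map $R(L^N/L^H)\to R(L/L^H)$ is flat.
\end{enumerate}
\end{thm}

There is also a global form, in which no prime is inverted.

\begin{cor}\label{Cglobal}
Let $X$ be a smooth projective curve over a noetherian scheme $S$. Let $G$ be cyclic, dihedral, $A_4$, $S_4$ or $A_5$, and let $\HH_G(X)$ be the stack of $G$-Galois covers of $X$ by smooth curves. For every normal subgroup $N$, the quotient morphism $\HH_G(X)\to\HH_{G/N}(X)$ is flat and a local complete intersection.
\end{cor}

\begin{rem}
\begin{enumerate}
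\item No earlier lifting theorem is used in the proof, so the lifting results listed above are recovered as special cases.
\item Theorem \ref{Tmain} does not follow from its case $N=G$ and a count of dimensions. For instance, $W[[x,y]]/(xy)\to W[[x]]$ is a finite map between flat complete intersections of equal dimension, but it misses a component. What rules this out is Proposition \ref{Plin}, together with the fact that a single obstruction class generates all the others.
\item We do not determine the smallest possible $A'$. Nor do we classify the extensions for which $W\to R(L)$ alone is flat.
\end{enumerate}
\end{rem}

\subsection{Outline of the paper}
We collect facts on ramification in \S\ref{Sram} and on deformation rings in \S\ref{Sdef}. In \S\ref{Sind} we deduce Theorem \ref{Tmain} from three propositions. The first bounds the number of equations of $R(L)$ (\S\ref{Seq}). The second compares the obstructions for $L$ and for $L^N$ (\S\ref{Slin}). The third bounds the number of parameters in characteristic $p$ (\S\ref{Spar}). Theorem \ref{Tconv} is proved in \S\ref{Sconv}.

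Playing a count of equations against the dimension of a special fiber is a familiar method for Galois deformation rings; see \cite{Maz,BIP}. The divisibility used in Lemma \ref{Lkey} is the one in Lubin's proof of Sen's theorem \cite{Lu}. Parameter counts like those of \S\ref{Spar} appear in \cite{Pr,OP}.

\subsection{Conventions}
Curves have geometrically connected fibers. Breaks are taken in the upper numbering, and the \emph{conductor} of a nontrivial character or cyclic extension is one more than its highest break. We write $d(L^H)$ for the different exponent of $L^H/k[[t]]$, and $d=d(L)=\sum_{g\ne1}i(g)$.

The group $G$ acts by conjugation on the module of derivations
\[
\Theta=L\,\partial_z=z^dL\,\partial_t.
\]
The groups $H^j(G,\Theta)$ are $k[[t]]$-modules, of finite length for $j>0$. For a subgroup $H$ we put $\Tr_H=\sum_{h\in H}h$.

\section{Ramification breaks}\label{Sram}

The results of this section will also be applied over larger algebraically closed fields.

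\subsection{Artin--Schreier--Witt theory}
Every $\ZZ/p^n$-valued character of $k((s))$ is given by a unique Witt vector $(f_1,\dots,f_n)$ whose entries are \emph{standard}, that is, polynomials in $s^{-1}$ with all exponents prime to $p$. If $f_1\ne0$, its breaks are
\begin{equation}\label{Ebreaks}
m_j=\max_{l\le j}\,p^{j-l}\deg f_l
\end{equation}
\cite{Ga}. We set $m_0=0$. For an integer $a\ge0$, the Witt vectors $w$ with $p^{n-j}\ord(w_j)\ge-a$ for all $j$ form a subgroup $\Fil_a$, and their characters have no break above $a$ \cite{Br}.

We use three consequences of \cite{Se}, Chapters III and IV. First, if $G=\ZZ/p^n$ and $\tau\in G$ has order $p$, then
\begin{equation}\label{Econd}
d+i(\tau)=p^n(m_n+1).
\end{equation}
Second, if $k[[y]]/k[[t]]$ is separable of degree $r$ with different exponent $d'$, then
\begin{equation}\label{Etrace}
\Tr\bigl(y^ak[[y]]\bigr)=t^{\lfloor(a+d')/r\rfloor}k[[t]].
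\end{equation}
Third, suppose that this extension is Galois and that $c-1$ exceeds all of its breaks. Then a character of $k((t))$ of conductor $c$ (resp.\ at most $c$) restricts to a character of $k((y))$ of conductor
\begin{equation}\label{Eres}
rc-d'\qquad(\text{resp.\ at most }rc-d').
\end{equation}

\subsection{Cyclic Sylow subgroups}\label{Ssylow}
Suppose that $P=\langle\sigma\rangle$ has order $p^n>1$, and let $(m_1,\dots,m_n)$ be the breaks of $L/L^P$. Write $L^P=k[[s]]$ with $s^e=t$, and choose $z$ so that $C$ acts on it through a faithful character $\lambda$. The group $C$ acts on $P$ through the Teichm\"uller lift of a character $\chi:C\to\mathbb F_p^\times$. Conjugating $\sigma(z)=z+az^{m_1+1}+\cdots$ by $C$ gives
\[
\chi=\lambda^{m_1}.
\]
Thus (a) means $\chi=1$, and (b) means $\chi=\lambda^{-1}\ne1$. In case (b) we have $e\mid p-1$, and $G$ is a Frobenius group. It follows that Oort type passes from $L$ to every $L/L^H$ and to every Galois subextension $L^N$; this is clear in case (c) too.

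By uniqueness of the standard Witt vector of $L/L^P$, the group $C$ acts on all of its entries through one character, determined by $\chi$. So all exponents of $s^{-1}$ in these entries lie in one class modulo $e$. This class is stable under multiplication by $p$, and it depends only on the actions of $C$ on $s$ and on $P$. In particular $m_j\equiv m_1\pmod e$ for $j\ge1$.

\subsection{The branch number}
If $p=2$ and $G$ is dihedral of order $2^{n+1}\ge4$, we write $Q$ for a cyclic subgroup of index $2$. In this case $(m_1,\dots,m_n)$ are the breaks of $L/L^Q$, and $c_0$ is the conductor of $L^Q/k[[t]]$. Note that quadratic conductors are even when $p=2$.

\begin{lem}\label{Lb}
\begin{enumerate}
\item In cases (a) and (b), if $G\ne1$, then $b(L)=1+\lceil m_n/e\rceil$.
\item If $G$ is a dihedral $2$-group, then $b(L)=c_0+(m_n+1)/2$.
\item If $G=(\ZZ/2)^2$, and the quadratic subextensions have conductors $c_1,c_2,c_3$, then $b(L)=(c_1+c_2+c_3)/2$.
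\item If $G=A_4$, and $c=i(g)$ for an involution $g$, then $b(L)=1+c/2$.
\end{enumerate}
\end{lem}

\begin{proof}
The weights $\varphi-\mu$ of the nontrivial subgroups of a cyclic group of order $r>1$ add up to $r$. Also $i(D)=1$ unless $D$ is a $p$-group. This proves (i) for $n=0$.

By \eqref{Econd}, the subgroups of a cyclic group of order $p^n>1$ contribute $p^n(m_n+1)$ to the sum in \eqref{Eb}. The remaining subgroups contribute $|G|-p^n$ in case (a) and $p^ne$ in case (b). In the dihedral case they contribute $2\sum_{g\notin Q}i(g)=2^{n+1}c_0$ (\cite{Se}, IV, Proposition 3). This gives (i) and (ii). In (iii) the sum is $2d=2(c_1+c_2+c_3)$, and in (iv) it is $6c+12$.
\end{proof}

\begin{lem}\label{Ldih}
If $G$ is a dihedral $2$-group, then all $m_j$ with $j\ge1$ are odd, and $m_j\ge2m_{j-1}+c_0-1$ for $j\ge2$.
\end{lem}

\begin{proof}
The break $m_1$ is odd. By induction we may take $j=n\ge2$ and assume $m_{n-1}$ odd. Let $w=(f_1,\dots,f_n)$ be the standard Witt vector of $L$ over $L^Q=k[[s]]$. Then $m_{n-1}=\deg f_{n-1}>2m_{n-2}$.

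The trace $\Tr w\in W_n(k((t)))$ represents the corestriction of the character of $w$. This corestriction is trivial, because the transfer $G\to Q$ kills the reflections, which generate $G$. The addition law for Witt vectors of length two gives
\begin{align*}
\Tr w={}&\Tr(f_1,\dots,f_{n-2},0,0)+(0,\dots,0,\Tr f_{n-1},0)\\
&+(0,\dots,0,\Tr f_n+\Nm f_{n-1}).
\end{align*}
If $f$ has a pole of order $a$ in $s$, then $\Tr f$ has a pole of order at most $(a-c_0+1)/2$ in $t$, by \eqref{Etrace}. So over $k((t))$ the first term lies in $\Fil_{2m_{n-2}}$ and the second in $\Fil_{m_{n-1}-1}$. The character of the third term therefore has no break $\ge m_{n-1}$.

Since $\Nm f_{n-1}$ has a pole of odd order $m_{n-1}$, the pole of $\Tr f_n$ must have order at least $m_{n-1}$. Hence $\deg f_n\ge2m_{n-1}+c_0-1>2m_{n-1}$. By \eqref{Ebreaks} we get $m_n=\deg f_n$, which is odd.
\end{proof}

\section{Deformation rings}\label{Sdef}

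In this section $G$ is arbitrary. Apart from the choice of $T$, the setup is that of \cite{BM}.

\begin{lem}\label{Linv}
Let $G$ act on $A[[Z]]$, lifting its action on $L$, and let $H\subseteq G$. Let $U$ be an $H$-invariant element that reduces to a uniformizer of $L^H$, for instance $U=\prod_{h\in H}h(Z)$. Then $A[[Z]]^H=A[[U]]$, and $A[[Z]]$ is free of rank $|H|$ over this ring.
\end{lem}

\begin{proof}
Freeness follows from Weierstrass division. For the invariants we may assume $A$ artinian and induct on its length. Take $0\ne\eps\in\m_A$ with $\eps\m_A=0$. After subtracting an element of $A[[U]]$, an invariant has the form $\eps f$ with $f\in L^H$. This lies in $A[[U]]$.
\end{proof}

A deformation over an artinian ring is thus a finite free $A[[T]]$-algebra with $G$-action. It has no nontrivial automorphisms, since it is \'etale once $T$ is inverted.

Forgetting $T$ maps the deformations over $k[\eps]$ onto $H^1(G,\Theta)$. The kernel consists of the elements $T=t+\eps f$ for the constant action, modulo those with $f\partial_t\in\Theta^G=t^{\lceil d/|G|\rceil}k[[t]]\partial_t$. So the tangent space has dimension
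\begin{equation}\label{Eh}
h_L=\dim H^1(G,\Theta)+\lceil d/|G|\rceil .
\end{equation}
Finite free algebras glue along fiber products of artinian rings, so Schlessinger's criterion \cite{Sch} yields the universal ring $R(L)$. Lemma \ref{Linv} yields the map $R(L^N)\to R(L)$.

\begin{defn}
A \emph{test} for $L$ consists of a surjection $A'\to A$ of artinian rings in $\CC$, a generator $\eps\ne0$ of its kernel with $\eps\m_{A'}=0$, and a deformation of $L$ over $A$.
\end{defn}

Given a test, lift each $g\in G$ to an automorphism $g'$ of $A'[[Z]]$. Then
\[
g'h'=(1+\eps\theta(g,h))\,(gh)'
\]
for a $2$-cocycle $\theta$ with values in $\Theta$. Its class in $H^2(G,\Theta)$ is the \emph{obstruction} of the test, and every cocycle in this class arises from some choice of the $g'$. The obstruction vanishes if and only if the action lifts to $A'$. By Lemma \ref{Linv}, the element $T$ then lifts as well.

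Let $\Ob(L)\subseteq H^2(G,\Theta)$ be the set of obstructions of all tests. Let $o_L$ be the obstruction of the test $W/p^2\to k$ with $\eps=p$. A test for $L$ induces a test for $L^N$, which we call its \emph{quotient}.

Write $R(L)=S/J$, where $S$ is a power series ring in $h_L$ variables over $W$. Given a test, lift $S\to A$ to $S\to A'$, restrict to $J$, and divide by $\eps$. This gives a linear form on $J/\m_SJ$. It does not depend on the lift, because $J\subseteq\m_S^2+pS$.

\begin{lem}\label{Lob}
Every linear form on $J/\m_SJ$ comes from a test. Sending it to the obstruction of that test defines a linear isomorphism $(J/\m_SJ)^*\cong\Ob(L)$.
\end{lem}

\begin{proof}
We follow \cite{Maz}, \S1.6. For large $a$, the surjection $S/(\m_SJ+\m_S^a)\to S/(J+\m_S^a)$ has kernel $J/\m_SJ$. Its pushouts realize all linear forms. It has an obstruction in $H^2(G,\Theta)\otimes J/\m_SJ$, and by functoriality the obstruction of any test is the contraction of this class with the associated form. If the contraction vanishes, then the deformation lifts, so the form is zero.
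\end{proof}

\begin{lem}\label{Lpres}
Suppose that every element of $\Ob(L^N)$ is the obstruction of the quotient of a test for $L$. Then $R(L)$ is a quotient of a power series ring in $h_L$ variables over $R(L^N)$ by an ideal with $\dim\Ob(L)+h_{L^N}-\dim\Ob(L^N)$ generators.
\end{lem}

\begin{proof}
Write $R(L^N)=\bar S/\bar J$ as above. Let $J'$ be the kernel of the surjection $S'=\bar S\,\hat\otimes_W S\to R(L)$. It is generated by $J$ and one element for each variable of $\bar S$, so by $\dim\Ob(L)+h_{L^N}$ elements. By Nakayama's lemma it suffices to show that $\bar J/\m_{\bar S}\bar J\to J'/\m_{S'}J'$ is injective.

Let $f\in\bar J\setminus\m_{\bar S}\bar J$. By the hypothesis and Lemma \ref{Lob}, there is a test for $L$ whose quotient defines a form that is nonzero on $f$. A lift $S'\to A'$ for this test kills $\m_{S'}J'$ and does not kill $f$.
\end{proof}

\section{The induction process}\label{Sind}

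Theorem \ref{Tmain} rests on the next three propositions.

\begin{prop}\label{Peq}
Let $L$ be of Oort type.
\begin{enumerate}
\item There is a $k[[t]]$-submodule $O\subseteq H^2(G,\Theta)$ containing $\Ob(L)$, with $h_L-\dim O\ge b(L)$.
\item $\Ob(L)\subseteq k[[t]]\cdot o_L$.
\end{enumerate}
\end{prop}

\begin{prop}\label{Plin}
Let $G$ be arbitrary and $N$ normal. Suppose that two tests for $L$ have obstructions $o_1,o_2$, and that their quotients have obstructions $\bar o_1,\bar o_2$. If $o_1=fo_2$ with $f\in k[[t]]$, then $\bar o_1=f\bar o_2$.
\end{prop}

\begin{prop}\label{Ppar}
If $L$ is of Oort type and $N$ is a minimal normal subgroup, then
\begin{equation}\label{Efiber}
\dim R(L)\otimes_{R(L^N)}k\le b(L)-b(L^N).
\end{equation}
\end{prop}

\begin{proof}[Proof of Theorem \ref{Tmain}]
Dimensions of closed fibers are subadditive under composition of local homomorphisms. So induction along a chief series extends \eqref{Efiber} to all normal subgroups. The case $N=G$, Lemma \ref{Lob} and Proposition \ref{Peq} (i) give
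\[
b(L)\le h_L-\dim O\le h_L-\dim\Ob(L)\le\dim R(L)/p\le b(L).
\]
Hence $h_L-\dim\Ob(L)=b(L)$, and $\Ob(L)=O$ is a $k[[t]]$-module. It contains $o_L$, so Proposition \ref{Peq} (ii) shows that
\[
\Ob(L)=k[[t]]\cdot o_L .
\]
The same statements hold for $L^N$.

Now take any element $f\,o_{L^N}$ of $\Ob(L^N)$. Some test for $L$ has obstruction $f\,o_L$. By Proposition \ref{Plin}, its quotient has obstruction $f\,o_{L^N}$. So Lemma \ref{Lpres} presents $R(L)$ over $R(L^N)$ with $h_L$ variables and $r=h_L-\delta$ equations. By \eqref{Efiber}, these equations reduce to a regular sequence over $k$. Flatness follows from \cite{Mat}, Corollary to Theorem 22.5. This proves (i).

For (ii), fix $x_1,\dots,x_\delta\in W[[X]]$ whose reductions complete those of the $f_j$ to a system of parameters of $k[[X]]$. The data in Problem \ref{prob} give an $A$-algebra map $A[[X]]/(f_1,\dots,f_r)\to A_0$. Lift the image of $x_j$ to $a_j\in\m_A$, and put
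\[
A'=A[[X]]/(f_1,\dots,f_r,\,x_1-a_1,\dots,x_\delta-a_\delta).
\]
Modulo $\m_A$ these equations form a regular sequence of finite colength, which does not depend on $A$. So $A'$ is finite and free over $A$, of rank equal to that colength. It maps to $A_0$, and $R(L)\to A'$ is the required deformation.
\end{proof}

\section{Counting equations}\label{Seq}

We prove Proposition \ref{Peq}. If $p\nmid|G|$, then $H^1(G,\Theta)=H^2(G,\Theta)=0$ and $h_L=b(L)$. So assume that $p$ divides $|G|$.

\subsection{The obstruction for one automorphism}
Let $H=\langle\sigma\rangle\subseteq G$ have order $q=p^n>1$, and put $\tau=\sigma^{q/p}$. Write $L^H=k[[s]]$, and let $m_n$ be the highest break of $L/L^H$. By \eqref{Econd}, the $k[[s]]$-module
\[
\Lambda_H:=s^{m_n+1}k[[s]]\,\partial_s
\]
generates $z^{i(\tau)}\Theta$ over $L$. Hence $\Lambda_H=(z^{i(\tau)}\Theta)^H$.

Given a test and a lift $\sigma'$ of $\sigma$, write $\sigma'^q=1+\eps\theta$. Then $\theta\in\Theta^H$, and $\theta$ represents the restriction of the obstruction to $H^2(H,\Theta)=\Theta^H/\Tr_H\Theta$.

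\begin{lem}\label{Lkey}
\begin{enumerate}
\item We have $\theta\in\Lambda_H$. Also $\Tr_H\Theta\subseteq\Lambda_H$.
\item For the test $W/p^2\to k$, if $\sigma'(Z)\equiv Z\pmod{Z^2}$, then $\theta$ generates $\Lambda_H$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $\tau'=\sigma'^{q/p}$ and $F=\tau'(Z)-Z$. Taylor expansion gives $\tau'(F)=F(Z+F)=(1+\Delta)F$, where $\Delta\equiv dF/dZ\pmod F$. Therefore
\[
\eps\theta(z)=\tau'^p(Z)-Z=\sum_{j=0}^{p-1}\tau'^j(F)=F\Phi,
\qquad \Phi=\sum_{j=0}^{p-1}\prod_{l=0}^{j-1}\tau'^l(1+\Delta).
\]
The reduction of $F$ to $L$ has order $i(\tau)$, so $F$ is not a zero divisor in $A[[Z]]$. Thus $\Phi=\eps\phi$ with $\phi\in L$, and $\theta(z)=(\tau z-z)\phi$. This shows that $\theta\in\Lambda_H$. Applying this to the test $k[\eps]\to k$ and $\sigma'=(1+\eps v)\sigma$ gives $\Tr_Hv\in\Lambda_H$ for all $v\in\Theta$.

In (ii), both $\tau'(Z)$ and $\Delta$ vanish at $Z=0$. Hence $\Phi(0)=p$, and $\phi$ is a unit.
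\end{proof}

\subsection{An index formula}
Let $\LL=\Frac L$. Suppose that a subgroup $H$ acts on $f\in\LL^\times$ through a character $\psi:H\to k^\times$. Then $M=L^Hf\partial_t$ is a $k[[t]]$-lattice in $\Hom_G(\Ind_H^G\psi,\LL\partial_t)$. Define
\[
\deg M=-\frac{\ord_zf}{|H|}-\frac{d(L^H)}2,
\]
and extend this additively to direct sums. For example, $\deg\Theta=-3d/2$ and $\deg\Theta^G=-\lceil d/|G|\rceil$.

\begin{lem}\label{Lindex}
Let $V_\bullet$ be a bounded exact complex of $k[G]$-modules, each a finite sum of modules $\Ind_H^G\psi$. Let $M^\bullet\subseteq\Hom_G(V_\bullet,\LL\partial_t)$ be a subcomplex whose terms are corresponding sums of lattices as above. Then
\[
\sum_j(-1)^j\dim_kH^j(M^\bullet)=\sum_j(-1)^j\deg M^j .
\]
\end{lem}

\begin{proof}
By Galois descent, $L\otimes_{k[[t]]}M^j$ is an $L$-lattice in $\Hom_k(V_j,\LL\partial_t)$. If $y$ is a uniformizer of $L^H$, then the determinant of $(g(y^af))$, for $g\in G/H$ and $0\le a<[G:H]$, has order $[G:H]\ord_zf+|G|\,d(L^H)/2$. So the length of $L\otimes M^j$ relative to the lattice $\Hom_k(V_j,L\partial_t)$ is $|G|\deg M^j$.

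The latter lattices form an exact complex. The Euler characteristic of $L\otimes M^\bullet$ is therefore the alternating sum of these relative lengths. It is also $|G|$ times that of $M^\bullet$.
\end{proof}

\subsection{Cases (a) and (b)}
Keep the notation of \S\ref{Ssylow}. A subscript $\chi$ denotes the $\chi$-eigenspace of $C$. The augmentation ideal of $k[P]$ has a generator on which $C$ acts through $\chi$. Multiplication by it gives an exact sequence of $k[G]$-modules
\[
0\to\chi\to k[P]\otimes\chi\to k[P]\to k\to0,
\]
whose middle terms are projective. It identifies $H^2(G,\Theta)$, compatibly with restriction to $P$, with $(\Theta^P/\Tr_P\Theta)_\chi$.

Put $O=(\Lambda_P/\Tr_P\Theta)_\chi$. By Lemma \ref{Lkey} (i), it contains $\Ob(L)$. By Lemma \ref{Lkey} (ii), the class $o_L$ generates $\Lambda_P/\Tr_P\Theta$ over $k[[s]]$. Averaging over $C$ shows that it generates $O$ over $k[[t]]$. This proves Proposition \ref{Peq} (ii).

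The complex
\[
0\to\Theta^G\to\Theta^C\to\Theta_\chi\to(\Lambda_P)_\chi\to0
\]
has cohomology $0$, $0$, $H^1(G,\Theta)$, $O$. So Lemma \ref{Lindex} and \eqref{Eh} give
\[
h_L-\dim O=\deg\Theta_\chi-\deg\Theta^C-\deg(\Lambda_P)_\chi .
\]
Over $L^C$, the module $\Theta^C$ is generated by $z\partial_z$. The module $\Theta_\chi$ is generated by $z\partial_z$ in case (a), and by $\partial_z$ in case (b). Since $m_n\equiv m_1\pmod e$, the module $(\Lambda_P)_\chi$ is generated by $s^{m_n+1}\partial_s=e\,s^{m_n}t\partial_t$. The right side is therefore $1+m_n/e$ in case (a) and $1+(m_n+1)/e$ in case (b). In both cases it equals $b(L)$.

\subsection{Case (c)}
Realize $G$ as a group of rotations of the $2$-sphere. The quotient has three branch points, with inertia groups $H_1,H_2,H_3$ of orders $(2,2,2^n)$ or $(2,3,3)$. In the dihedral case we take $H_3=Q$. The preimage of a figure eight that separates the three branch points is the $1$-skeleton of a cell decomposition of the sphere. Its chains form an exact sequence
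\[
0\to k\to\bigoplus_jk[G/H_j]\to k[G]^2\to k[G]\to k\to0 .
\]
So classes in $H^2(G,\Theta)$ are represented by triples $(\theta_j)\in\bigoplus_j\Theta^{H_j}$ whose traces to $\Theta^G$ add up to zero, modulo the image of $\Theta^2$. By looking at the boundary of the cell fixed by $H_j$, one sees that $\theta_j$ represents the restriction of the class to $H_j$.

Put $\Lambda_j=\Lambda_{H_j}$ if $H_j$ is a $2$-group, and $\Lambda_j=\Theta^{H_j}$ if $|H_j|=3$. Let $O$ consist of the classes with $\theta_j\in\Lambda_j$ for all $j$. It contains $\Ob(L)$ by Lemma \ref{Lkey} (i). Let $\Lambda_0\subseteq\Theta^G$ be the sum of the traces of the $\Lambda_j$. The complex
\[
0\to\Theta^G\to\Theta\to\Theta^2\to\Lambda_1\oplus\Lambda_2\oplus\Lambda_3\to\Lambda_0\to0
\]
has cohomology $0$, $0$, $H^1(G,\Theta)$, $O$, $0$.

Write $L^{H_j}=k[[y_j]]$, $d_j=d(L^{H_j})$ and $b_j=b(L/L^{H_j})$. Then $\Lambda_j=y_j^{b_j+d_j}k[[y_j]]\partial_t$, so Lemma \ref{Lindex} gives
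\[
h_L-\dim O=\tfrac32(d_1+d_2+d_3-d)+b_1+b_2+b_3+\deg\Lambda_0 .
\]
The terms on the right are as follows.
\begin{itemize}
\item For $G$ dihedral and $j=1,2$, we have $b_j=i(H_j)$ and $d_j=(d-b_j)/2$. Half of the reflections are conjugate into each of $H_1,H_2$, so $b_1+b_2=2c_0$. Also $b_3=m_n+1$ and $d_3=c_0$. By \eqref{Etrace}, the trace of $\Lambda_3$ has degree $-\lfloor(m_n+1+2c_0)/2\rfloor$.
\item For $G=A_4$, we have $d=3c+8$, $(b_j)=(c,1,1)$ and $(d_j)=(c+4,c+2,c+2)$, with $c$ even. The trace of $\Lambda_1$ has degree $-\lfloor(3c+8)/6\rfloor$.
\end{itemize}
In both cases $\sum d_j=d$, $\sum b_j=2b(L)$ and $\deg\Lambda_0\ge-b(L)$. This proves Proposition \ref{Peq} (i).

For (ii), suppose first that $G$ is dihedral, generated by reflections $g_1,g_2$ with $Q=\langle g_1g_2\rangle$. If $|H|=2$, then $\Tr_H\Theta=\Lambda_H$ by \eqref{Etrace}. So in any test $g_1,g_2$ lift to involutions $g_1',g_2'$, and these give an action of the infinite dihedral group $D_\infty$.

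Write $(g_1'g_2')^{2^n}=1+\eps\theta$. Conjugation by $g_j'$ inverts this element and $p=2$, so $\theta$ is $G$-invariant. Thus $\theta\in\Lambda_Q\cap\Theta^G$. The obstruction is the image of the class of the extension $1\to\ZZ\to D_\infty\to G\to1$ under the map $\ZZ\to\Theta$ sending $1$ to $\theta$. It therefore depends $k[[t]]$-linearly on $\theta$.

By Artin--Schreier theory, an involution of $L$ with break $l$ has the form $z\mapsto z(1+z^l)^{-1/l}$ in a suitable coordinate. It lifts to the involution $Z\mapsto-Z(1+Z^l)^{-1/l}$ over $W$. So for the test $W/p^2\to k$ we can arrange that $g_j'(Z)\equiv-Z\pmod{Z^2}$ for both $j$. By Lemma \ref{Lkey} (ii), the resulting $\theta$ generates $\Lambda_Q$. Being $G$-invariant, it generates $\Lambda_Q\cap\Theta^G$ over $k[[t]]$. This proves (ii) for dihedral groups.

Finally let $G=A_4$. Restriction identifies $H^2(G,\Theta)$ with $H^2(P,\Theta)^C$, and $P$ is dihedral of order $4$. Hence $\Ob(L)\subseteq(L^P\cdot o_L)^C=k[[t]]\cdot o_L$. \qed

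\section{Obstructions and quotients}\label{Slin}

We prove Proposition \ref{Plin}. Put $u=\prod_{h\in N}h(z)$, so that $L^N=k[[u]]$. Let $E=L\partial_u$ be the $G$-module of continuous derivations $k[[u]]\to L$, and let $\bar\Theta=E^N=k[[u]]\partial_u$. Let $\Gamma$ be the free group on the set $G$, and $\Gamma_0$ the kernel of $\Gamma\to G/N$. Since $\Gamma$ is free, the inflation-restriction sequence gives a $k[[t]]$-linear isomorphism
\begin{equation}\label{EH2}
H^2(G/N,\bar\Theta)\cong\Hom(\Gamma_0,\bar\Theta)^\Gamma\big/\{\xi|_{\Gamma_0}:\xi\in Z^1(\Gamma,\bar\Theta)\}.
\end{equation}

Consider one test. Choose lifts $g'$ as in \S\ref{Sdef}, with cocycle $\theta$, and define
\[
\iota:A'[[U]]\to A'[[Z]],\qquad U\mapsto\prod_{h\in N}h'(Z).
\]
By Lemma \ref{Linv}, the reduction of $\iota$ modulo $\eps$ is the inclusion of the $N$-invariants. For each $g\in G$, lift its action on $A[[U]]$ arbitrarily to $A'[[U]]$. Now every $\gamma\in\Gamma$ acts on $A'[[Z]]$ and on $A'[[U]]$, by automorphisms that we denote $\gamma'$ and $\bar\gamma'$.

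For $\gamma\in\Gamma_0$ we have $\bar\gamma'=1+\eps\bar\theta(\gamma)$. With a suitable sign in \eqref{EH2}, the homomorphism $\bar\theta$ represents the obstruction of the quotient test.

Two ring homomorphisms that agree modulo $\eps$ differ by a derivation. So we can define elements $\xi(\gamma)$ and $\alpha(\gamma)$ of $E$ by
\[
\gamma'\,\iota\,\bar\gamma'^{-1}=\iota+\eps\xi(\gamma)\quad(\gamma\in\Gamma),
\qquad
\gamma'\,\iota=\iota+\eps\alpha(\gamma)\quad(\gamma\in\Gamma_0).
\]
Then $\xi\in Z^1(\Gamma,E)$, and
\begin{equation}\label{Exi}
\xi|_{\Gamma_0}=\alpha-\bar\theta .
\end{equation}

We claim that $\alpha$ is a $k[[t]]$-linear function of $\theta$, given by a formula that does not depend on the test. Let $\gamma\in\Gamma_0$ have image $g\in N$. For $h\in N$ we have $\gamma'h'=(1+\eps\theta_{\gamma,h})(gh)'$. Here $\theta_{\gamma,h}$ is a $\ZZ[G]$-linear combination of values of $\theta$, with coefficients determined by the word $\gamma$ and by $h$. Applying $\gamma'$ to the product that defines $\iota(U)$ gives
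\[
\alpha(\gamma)(u)=u\sum_{h\in N}\frac{\theta_{\gamma,h}(ghz)}{ghz},
\]
which proves the claim.

Now take two tests with $o_1=fo_2$. Every cocycle in the class $o_1$ comes from a choice of lifts, so we may assume that $\theta_1=f\theta_2$. Then $\alpha_1=f\alpha_2$. By \eqref{Exi}, the equivariant homomorphism $\beta=\bar\theta_1-f\bar\theta_2$ is the restriction of the cocycle $\zeta=f\xi_2-\xi_1\in Z^1(\Gamma,E)$.

For $\gamma\in\Gamma$ and $\gamma_0\in\Gamma_0$, evaluate $\zeta$ on $\gamma_0\gamma=\gamma(\gamma^{-1}\gamma_0\gamma)$. This gives
\[
\beta(\gamma_0)+\gamma_0\zeta(\gamma)=\zeta(\gamma)+\gamma\beta(\gamma^{-1}\gamma_0\gamma)=\zeta(\gamma)+\beta(\gamma_0).
\]
So $\zeta$ takes its values in $E^N=\bar\Theta$. Hence $\beta$ is zero in \eqref{EH2}, which says that $\bar o_1=f\bar o_2$. \qed

\section{Counting parameters}\label{Spar}

\subsection{Geometric setup}\label{Sgeom}
Let $X$ be a smooth projective curve over a noetherian scheme $S$. An object of $\HH_G(X)$ is a smooth projective curve with a $G$-action that is faithful on fibers, together with an identification of the quotient with the pullback of $X$. By Lemma \ref{Linv}, quotients of such curves are smooth and commute with base change.

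The stack $\HH_G(X)$ is Deligne--Mumford and locally of finite type over $S$. Indeed, the separable covers with smooth source form an open substack of the stack of stable maps \cite{AO}, they have no infinitesimal automorphisms, and forgetting the $G$-action is representable and unramified.

We use the local-global principle (\cite{BM}, \S3) in the following form. Given a deformation of the base curve, deforming a $G$-cover is equivalent to deforming one local extension above each branch point.

By the theorem of Harbater, Katz and Gabber \cite{Ka}, the extension $L$ is the completion at $t=0$ of a $G$-cover $Y\to\PP^1_k$ that is \'etale outside $\{0,\infty\}$ and at most tame at $\infty$. We always keep the tame branch point, if there is one, at $T=\infty$. A deformation of $L$ over $B\in\CC$ is then the same thing as a deformation $Y_B\to\PP^1_B$.

Suppose that $B$ is a domain, and let $\Omega$ be an algebraic closure of $\Frac B$. Let $\kappa$ be $k$ or $\Frac W$, according to the characteristic of $B$. The \emph{number of parameters} of the $G$-cover $Y_\Omega\to\PP^1_\Omega$ is the least transcendence degree over $\kappa$ of an algebraically closed field $\Omega_0$, with $\kappa\subseteq\Omega_0\subseteq\Omega$, over which the cover is defined.

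\begin{lem}\label{Ldim}
\begin{enumerate}
\item The dimension of $R(L)\otimes_{R(L^N)}k$ is the largest number of parameters of $Y_\Omega$, for deformations over domains $B$ of characteristic $p$ with $Y_B/N$ constant.
\item If $R(L)$ is flat over $W$, then $\dim R(L)/p$ is the largest number of parameters of $Y_\Omega$, for deformations over domains of characteristic zero.
\end{enumerate}
\end{lem}

\begin{proof}
Take an \'etale chart of $\HH_G(\PP^1_W)$ at $Y$, and impose the closed condition at $\infty$. This gives a $W$-scheme of finite type whose complete local ring at a point $x$ is $R(L)$. The generizations of $x$ are exactly the images of the generic points of the domains $B$. The chart is quasi-finite over the stack, so the transcendence degree of the residue field of such a point is the number of parameters. This proves (ii). For (i), apply the same argument to the fiber of this scheme over the point $Y/N$ of $\HH_{G/N}(\PP^1_W)$.
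\end{proof}

For $x\in\Omega$, let $L_x$ be the local extension of $Y_\Omega$ at a point above $T=x$. Define $b(L_x)$ by \eqref{Eb}, in any characteristic. It equals $1$ at a tame branch point.

\begin{lem}\label{Ladd}
We have $b(L)=\sum_{x\in\Omega}b(L_x)$.
\end{lem}

\begin{proof}
For $g\ne1$, the ring $B[[Z]]/(gZ-Z)$ is free of rank $i(g)$ over $B$. So $i(g)$ is the number of fixed points of $g$ on $Y_\Omega$ that do not lie above $\infty$, counted with multiplicity. Substitute this in \eqref{Eb}, and group the points into $G$-orbits.
\end{proof}

\subsection{Proof of Proposition \ref{Ppar}}
Take $B$ as in Lemma \ref{Ldim} (i), and let $\bar L_x$ be the local extensions of $Y_\Omega/N$. Thus $\bar L_0$ is the base change of $L^N$, and $\bar L_x$ is trivial for $x\ne0$.

Suppose that the branch points and all the $L_x$ are defined over an algebraically closed field $\Omega_0\supseteq k$. Then so is $Y_\Omega$. Indeed, a compositum of Harbater--Katz--Gabber covers and a Kummer cover gives a cover $X'\to\PP^1_{\Omega_0}$ over which the normalized pullback of $Y_\Omega$ is \'etale. Every \'etale cover of $X'_\Omega$ is defined over $\Omega_0$ (\cite{SGA}, X, Corollaire 1.8). So $Y_\Omega$ is a quotient of a Galois cover defined over $\Omega_0$.

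By Lemma \ref{Ladd}, it now suffices to show that the pair $(x,L_x)$ depends on at most $b(L_x)-b(\bar L_x)$ parameters, for each branch point $x$. Let $I$ be the Galois group of $L_x$. Note that $N$ has prime order, unless $G=A_4$ and $N=(\ZZ/2)^2$.

If $x\ne0$, then $I\subseteq N$, and the position of $x$ uses one parameter. A tame extension needs no more. A $\ZZ/p$-extension with break $m$ needs at most $m=b(L_x)-1$ more. A $(\ZZ/2)^2$-extension needs at most $c_1/2+c_2/2\le b(L_x)-1$ more.

If $x=0$, then $IN=G$. As $N$ is abelian, $I\cap N$ is normal in $G$. So either $I\cap N=1$ and $L_0=\bar L_0$, or $I=G$. Assume that $I=G$. From now on, breaks and conductors refer to $L_0$.

\emph{Cases (a) and (b).} If $p\nmid|N|$, then $G$ is cyclic, and $L_0$ is the compositum of $\bar L_0$ with a tame extension. It needs no parameters, and $b(L_0)\ge b(\bar L_0)$ because $b-1$ is the highest break of a nontrivial cyclic extension.

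If $|N|=p$, let $(f_1,\dots,f_n)$ be the standard Witt vector of $L_0$ over $\Omega[[s]]$. The entries $f_1,\dots,f_{n-1}$ are defined over $k$. By \S\ref{Ssylow}, all exponents lie in the same class modulo $e$ as for $L$, namely $0$ or $-1$. So $L_0$ is of Oort type. There are $\lceil m_n/e\rceil$ positive integers up to $m_n$ in this class. Since $m_n\ge pm_{n-1}$, at least $\lceil m_{n-1}/e\rceil$ of them are divisible by $p$. The number of coefficients of $f_n$ is thus at most
\[
\lceil m_n/e\rceil-\lceil m_{n-1}/e\rceil\le b(L_0)-b(\bar L_0).
\]

\emph{The group $A_4$.} Here $L_0$ is the Galois closure of a quadratic extension of $\Omega[[t^{1/3}]]$ of conductor $c$. This needs at most $c/2=b(L_0)-b(\bar L_0)$ parameters.

\emph{The group $(\ZZ/2)^2$.} Let $c_1$ be the conductor of $\bar L_0$, and let $c_2\le c_3$ be the other two conductors. Then $c_1\le c_3$. We need at most $c_2/2\le(c_2+c_3-c_1)/2=b(L_0)-b(\bar L_0)$ parameters.

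\emph{Dihedral groups with $n\ge2$.} Here $N$ is the center, and $b(L_0)-b(\bar L_0)=(m_n-m_{n-1})/2$. The extension $L_0$ and the base change of $L$ have the same $N$-invariants. So $L_0$ is the twist of the latter by the quadratic character of a standard polynomial $f\in\Omega[t^{-1}]$.

For $\rho\in\Aut(\Omega/k)$, the twist by $\rho(f)$ has the same breaks as $L_0$. Hence the character of $f-\rho(f)$ has conductor at most $m_n+1$ over $L_0^Q$. By \eqref{Eres} and Lemma \ref{Ldih},
\[
\deg(f-\rho(f))\le\max\Bigl(c_0-1,\ \frac{m_n+c_0-1}2\Bigr)\le m_n-m_{n-1}.
\]
So the coefficients of $f$ in degrees above $m_n-m_{n-1}$ are fixed by every $\rho$, and they lie in $k$. Since $m_n-m_{n-1}$ is even, exactly $(m_n-m_{n-1})/2$ odd degrees remain. \qed

\medskip
The proof of Theorem \ref{Tmain} is now complete.

\subsection{Proof of Corollary \ref{Cglobal}}
After a flat base change, we may assume that $S$ is the spectrum of a complete local ring $A$ with algebraically closed residue field, and check the assertion at a cover defined over that field. In residue characteristic zero the morphism is smooth, since on complete local rings it only forgets the positions of some branch points.

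In residue characteristic $p$, an inertia group is a subgroup of $G$ of the form $P\rtimes C$. So it is cyclic, or dihedral of order $2p^n$, or $A_4$ with $p=2$. All the local extensions $L_x$ are therefore of Oort type. By the local-global principle, the map on complete local rings is the completed tensor product of $A$ with the maps $R(\bar L_x)\to R(L_x)$, where $x$ runs over the branch points. Now apply Theorem \ref{Tmain} (i). \qed

\section{Proof of Theorem \ref{Tconv}}\label{Sconv}

Theorem \ref{Tmain} shows that (i) implies (ii).

To see that (ii) implies (iii), we may take $H=G$. Apply Problem \ref{prob} to a surjection $A=R(L^N)[[X_1,\dots,X_a]]\to A_0=R(L)$ and the universal deformation. We obtain maps $R(L)\to A'\to R(L)$ of $R(L^N)$-algebras whose composite is the identity. So $R(L)$ is a direct summand of a flat $R(L^N)$-module.

It remains to show that (iii) implies (i).

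\subsection{Four excluded groups}

\begin{prop}\label{Pexcl}
Let $G$ be $(\ZZ/p)^2$ with $p$ odd, or one of $(\ZZ/2)^3$, $\ZZ/4\times\ZZ/2$, $Q_8$ with $p=2$. If $R(L)$ is flat over $W$, then there is a central subgroup $N$ of order $p$ such that $R(L)$ is not flat over $R(L^N)$.
\end{prop}

\begin{proof}
Suppose that all of these maps are flat. Fix a deformation of $L$ over a domain of characteristic zero; we call it \emph{the lift}. By Lemma \ref{Ladd}, any such deformation has $b(L)$ branch points, and hence at most $b(L)$ parameters. So $\dim R(L)/p\le b(L)$ by Lemma \ref{Ldim} (ii). Each $L^N$ is of Oort type, so $\dim R(L^N)/p=b(L^N)$. By flatness,
\begin{equation}\label{Eexcess}
\dim R(L)\otimes_{R(L^N)}k\le n_N:=b(L)-b(L^N).
\end{equation}
Here $n_N$ is the number of branch points of the lift with inertia group $N$. Likewise, the conductor of a character of $G$ is the number of branch points of the lift at which it is ramified.

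We contradict \eqref{Eexcess} by twisting. Twist $Y$ by the $N$-valued character of a function $f\in k((\varpi))(t)$ that reduces to zero modulo $\varpi$ and whose poles specialize to $t=0$. After a finite extension of $k((\varpi))$, normalize $\PP^1_{k[[\varpi]]}$ in the twisted cover. The special fiber is reduced and birational to $Y$. If the twist has genus at most that of $Y$, then comparing arithmetic genera shows that the special fiber is $Y$ itself. We then have a deformation with constant quotient, to which Lemma \ref{Ldim} (i) applies. Any algebraically closed field of definition of the twist that contains $k$ also contains the branch points of the character of $f$ and the coefficients of its standard forms at those points.

Take for $f$ a standard polynomial of degree less than $c$, with algebraically independent coefficients in $\varpi k[[\varpi]]$. It has $\lfloor c(p-1)/p\rfloor$ coefficients. So if this twist does not raise the genus, then
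\begin{equation}\label{Etwist}
\lfloor c(p-1)/p\rfloor\le n_N .
\end{equation}
For abelian $G$, this applies when $c$ is the least conductor of a character that is nontrivial on $N$, since then no conductor increases.

\emph{Elementary abelian groups.} Let $G=(\ZZ/p)^r$, and let $\psi\ne1$ be a character of least conductor $c$. Its $c$ branch points are shared among the $p^{r-1}$ subgroups of order $p$ on which $\psi$ is nontrivial. One of these has $n_N\le\lfloor c/p^{r-1}\rfloor$. Since $c\ge2$, this contradicts \eqref{Etwist}, both for $p$ odd with $r=2$ and for $p=2$ with $r=3$.

\emph{The group $\ZZ/4\times\ZZ/2$.} Let $N_0=2G$, and let $N_1,N_2$ be the other subgroups of order $2$. Write $n_j=n_{N_j}$, and assume that $n_1\le n_2$. Let $a_1,a_2$ count the branch points of the lift belonging to the two cyclic subgroups of order $4$. The three quadratic conductors are
\[
a_1+a_2,\qquad a_1+n_1+n_2,\qquad a_2+n_1+n_2 .
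\]
They are even and positive, and none exceeds both of the others. Hence $a_1,a_2\ge1$, and the last two conductors are at least $2n_1+2$.

The characters that are nontrivial on $N_0$ are those of order $4$, and their least conductor is $c=a_1+a_2+n_0+n_1$. So \eqref{Etwist} for $N_0$ gives $n_0\ge n_1+1$, and thus $c\ge2n_1+3$. The first quadratic character above is trivial on $N_1$. Therefore every character that is nontrivial on $N_1$ has conductor at least $2n_1+2$. This contradicts \eqref{Etwist} for $N_1$.

\emph{The group $Q_8$.} Let $N$ be the center, and put $b=b(L)$. Define $w$ by $d(L^N)=2w+2$, so that $b(L^N)=w+1\le b$ and $n_N=b-w-1$. The largest of the three quadratic conductors occurs at least twice, so all three are at most $w$. By \eqref{Eb}, the conductor of $L/L^N$ is
\[
i(N)=4b-d(L^N).
\]

If $b\le2w$, then \eqref{Eres} shows that twisting by a character of conductor at most $b$ does not raise $i(N)$. So \eqref{Etwist} gives $\lfloor b/2\rfloor\le b-w-1$. This says that $\lceil b/2\rceil>w$, a contradiction.

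Suppose that $b>2w$. Write $Y/N$ as $x_j^2+x_j=f_j$ for $j=1,2$, with $f_j$ standard. The further equation
\[
x_3^2+x_3=f_1x_1+f_1x_2+f_2x_2
\]
defines a $Q_8$-cover $Y_0$. Indeed, the three involutions of $Y/N$ lift by adding $x_1$, $x_1+x_2$ or $x_2$ to $x_3$, and each lift has order $4$. On $Y/N$, the right side has a pole of order at most $6(w-1)$. So the conductor of $Y_0\to Y/N$ is less than $6w-2=8w-d(L^N)$.

The cover $Y$ is the twist of $Y_0$ by a standard polynomial $\bar f$. By \eqref{Eres} and the assumption $b>2w$, the character of $\bar f$ has conductor $b$. In particular $b=2w+2r$ for some $r>0$. Choose
\[
f=\frac{F(t)}{t^{2w-1}\prod_{j=1}^r(t-y_j)^2}
\]
reducing to $\bar f$, where $\deg F<b-1$, and where the $y_j\in\varpi k[[\varpi]]$ and the coefficients of $F$ are algebraically independent over $k$.

Twist $Y_0$ by $f$; this is the twist of $Y$ by $f-\bar f$. As a cover of $Y/N$, it has conductor at most $8w-d(L^N)$ above $0$, and at most $2$ at each of the $4r$ points above the $y_j$. The total is at most $i(N)$, so the genus does not increase. The $y_j$, the $r$ standard coefficients at these points, and the $w$ standard coefficients at $0$ are algebraically independent. This gives $w+2r=n_N+1$ parameters, which contradicts \eqref{Eexcess}.
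\end{proof}

\subsection{End of the proof}
Assume (iii). Taking $N=H$ shows that every $R(L/L^H)$ is flat over $W$. So $P$ contains none of the groups of Proposition \ref{Pexcl}. We use the following fact (\cite{Go}, Theorem 5.4.10): a $p$-group with no noncyclic abelian normal subgroup is cyclic, or else $p=2$ and it is dihedral, semidihedral or generalized quaternion.

If $p$ is odd, it follows that $P$ is cyclic. If $p=2$, then every noncyclic abelian subgroup of $P$ is a four-group, and so is its own centralizer in $P$. If one of them is normal, then $P$ is dihedral of order $4$ or $8$. Otherwise $P$ is cyclic or dihedral, since semidihedral and generalized quaternion groups contain $Q_8$.

We may assume that $G$ is not cyclic and that $C\ne1$. Take a lift $Y_\Omega$ to characteristic zero, and consider its points that do not lie above $\infty$. Their stabilizers are cyclic, and each $g\ne1$ fixes exactly $i(g)$ of them. In particular $C$ fixes one point $y$ and permutes the others freely. Since $G$ is not cyclic, $P$ does not fix $y$.

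If $P$ is cyclic, then $C$ acts freely on the $m_1+1$ fixed points of $P$. So $e$ divides $m_1+1$, and we are in case (b).

Suppose that $P$ is dihedral. No element $\gamma\ne1$ of $C$ centralizes $P$, for otherwise $P$ would fix the unique fixed point $y$ of $\gamma$. So $C$ embeds in $\Aut(P)$, which is a $2$-group unless $P=(\ZZ/2)^2$. Hence $G=A_4$, and we are in case (c). \qed

\begin{thebibliography}{99}

\bibitem{AO} D.~Abramovich and F.~Oort. Stable maps and Hurwitz schemes in mixed characteristics. \emph{Contemp. Math.}, 276:89--100, 2001.

\bibitem{BM} J.~Bertin and A.~M\'ezard. D\'eformations formelles des rev\^etements sauvagement ramifi\'es de courbes alg\'ebriques. \emph{Invent. Math.}, 141:195--238, 2000.

\bibitem{BIP} G.~B\"ockle, A.~Iyengar and V.~Pa\v{s}k\=unas. On local Galois deformation rings. \emph{Forum Math. Pi}, 11, 2023.

\bibitem{BW} I.~Bouw and S.~Wewers. The local lifting problem for dihedral groups. \emph{Duke Math. J.}, 134:421--452, 2006.

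\bibitem{Br} J.-L.~Brylinski. Th\'eorie du corps de classes de Kato et rev\^etements ab\'eliens de surfaces. \emph{Ann. Inst. Fourier}, 33(3):23--38, 1983.

\bibitem{CM} G.~Cornelissen and A.~M\'ezard. Rel\`evements des rev\^etements de courbes faiblement ramifi\'es. \emph{Math. Z.}, 254:239--255, 2006.

\bibitem{Da} H.~Dang. Deforming cyclic covers in towers. arXiv:2010.13614.

\bibitem{Ga} M.~Garuti. Linear systems attached to cyclic inertia. \emph{Proc. Sympos. Pure Math.}, 70:377--386, 2002.

\bibitem{Go} D.~Gorenstein. \emph{Finite groups}. Second edition, Chelsea, 1980.

\bibitem{GM} B.~Green and M.~Matignon. Liftings of Galois covers of smooth curves. \emph{Compositio Math.}, 113:237--272, 1998.

\bibitem{Ha} T.~Hayashi. The strong Oort conjecture in odd characteristic. Preprint, 2026, arXiv:2612.26207.

\bibitem{KR} J.~Kalita and A.~Ray. The refined local lifting conjecture for metacyclic groups. Preprint, 2026, arXiv:2611.29297.

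\bibitem{Ka} N.~Katz. Local-to-global extensions of representations of fundamental groups. \emph{Ann. Inst. Fourier}, 36(4):69--106, 1986.

\bibitem{Lu} J.~Lubin. Sen's theorem on iteration of power series. \emph{Proc. Amer. Math. Soc.}, 123:63--66, 1995.

\bibitem{Mat} H.~Matsumura. \emph{Commutative ring theory}. Cambridge University Press, 1986.

\bibitem{Maz} B.~Mazur. Deforming Galois representations. In \emph{Galois groups over $\mathbb Q$}, pages 385--437. Springer, 1989.

\bibitem{ObA4} A.~Obus. The local lifting problem for $A_4$. \emph{Algebra Number Theory}, 10:1683--1693, 2016.

\bibitem{Ob} A.~Obus. A generalization of the Oort conjecture. \emph{Comment. Math. Helv.}, 92:551--620, 2017.

\bibitem{OP} A.~Obus and R.~Pries. Wild tame-by-cyclic extensions. \emph{J. Pure Appl. Algebra}, 214:565--573, 2010.

\bibitem{OW} A.~Obus and S.~Wewers. Cyclic extensions and the local lifting problem. \emph{Ann. of Math.}, 180:233--284, 2014.

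\bibitem{OSS} F.~Oort, T.~Sekiguchi and N.~Suwa. On the deformation of Artin--Schreier to Kummer. \emph{Ann. Sci. \'Ecole Norm. Sup.}, 22:345--375, 1989.

\bibitem{Pa} G.~Pagot. Rel\`evement en caract\'eristique z\'ero d'actions de groupes ab\'eliens de type $(p,\dots,p)$. Thesis, Bordeaux, 2002.

\bibitem{Pop} F.~Pop. The Oort conjecture on lifting covers of curves. \emph{Ann. of Math.}, 180:285--322, 2014.

\bibitem{Pr} R.~Pries. Equiramified deformations of covers in positive characteristic. arXiv:math/0403056.

\bibitem{Sa} M.~Sa\"idi. Fake liftings of Galois covers between smooth curves. In \emph{Galois--Teichm\"uller theory and arithmetic geometry}, Adv. Stud. Pure Math. 63, 2012.

\bibitem{Sch} M.~Schlessinger. Functors of Artin rings. \emph{Trans. Amer. Math. Soc.}, 130:208--222, 1968.

\bibitem{Se} J.-P.~Serre. \emph{Corps locaux}. Second edition, Hermann, 1968.

\bibitem{SGA} A.~Grothendieck. \emph{Rev\^etements \'etales et groupe fondamental (SGA 1)}. Lecture Notes in Math. 224, Springer, 1971.

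\bibitem{We} B.~Weaver. The local lifting problem for $D_4$. \emph{Israel J. Math.}, 228:587--626, 2018.

\end{thebibliography}

\end{document}
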